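\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathptmx,fullpage,enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\abs}[1]{\left|#1\right|}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title{Symmetry and Liouville Theorems for the Scalar Curvature Equation with Monotone Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J61, 35B06, 35B53, 53C21}

\begin{document}

\begin{abstract}
We study positive solutions of
\[
\Delta u+K(x)u^{(n+2)/(n-2)}=0\qquad\text{in }\R^n,\quad n\ge3,
\]
where $K$ lies between two positive constants and nothing is assumed about $u$ at infinity. If $K$ is continuous, radial, nonincreasing and nonconstant, we prove that every solution is radial. If $K$ has bounded derivatives and increases in one direction, we prove that there is no solution for $n=3,4$, and that solutions can exist for every $n\ge5$. The main tool is a Harnack-type inequality, valid in all dimensions, in which monotonicity of $K$ takes the place of the usual smoothness and flatness conditions.
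\end{abstract}

\maketitle

\section{Introduction}

A basic question of conformal geometry is which functions on $\R^n$, $n\ge3$, are scalar curvatures of metrics $u^{4/(n-2)}dx^2$, and what these metrics look like. Up to a constant factor, the curvature $K$ and the conformal factor $u$ are related by
\begin{equation}\label{eq:main}
\Delta u+K(x)u^{\frac{n+2}{n-2}}=0,\qquad u>0,\qquad\text{in }\R^n.
\end{equation}
For solutions that decay like $\abs x^{2-n}$, monotonicity of $K$ has well known consequences. The Kazdan--Warner identity excludes such solutions if $K$ increases in one direction or along rays. The method of moving planes \cite{GNN} shows that suitably decaying solutions inherit the symmetry of a radially decreasing $K$. However, the complete metrics are exactly among the solutions that do not decay so fast. In this article we ask what remains of these conclusions when $u$ is an arbitrary solution.

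For constant $K$, all solutions were classified by Caffarelli--Gidas--Spruck \cite{CGS}. Ding--Ni \cite{DN} studied radial solutions for radial $K$. They showed that there are none if $K$ increases, and they found infinitely many slowly decaying ones for decreasing $K$. Bianchi \cite{B} removed the symmetry assumption from the nonexistence result. Lin \cite{Lin} extended it to functions that increase along rays to a finite positive limit, and also treated certain functions of $x_1$ alone. Recently Xu--Yang \cite{XY} took up the question of removing the decay assumption for monotone $K$, and extended the results for outward increasing $K$ to operators of other orders.

The case of radially decreasing $K$ is different, because solutions exist and the issue is whether they are all radial. Symmetry theorems are available when the behavior of $u$ at infinity is known in advance; see for instance \cite{GNN,Naito,AB}. To obtain this behavior from the equation, one has to rule out concentration near infinity. This was done by Chen--Lin \cite{CL1,CL3}, Lin \cite{Lin3}, Zhang \cite{Z} and Taliaferro--Zhang \cite{TZ2} under quantitative conditions on $K$, such as flatness inequalities or power bounds on $\nabla K$. Some condition is necessary. For $n\ge6$, the examples of \cite{TZ1} give, after an inversion, arbitrarily large solutions with $K$ very close to a constant. To the best of our knowledge, it has not been known whether monotonicity alone forces symmetry. Nor has it been known whether a general $K$ that increases in one direction admits a solution.

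We answer both questions for curvatures that are bounded between positive constants. The following assumptions will be used.
\begin{enumerate}[label=(K\arabic*),leftmargin=5em]
\item\label{K1} $K$ is continuous on $\R^n$ and $\Lambda^{-1}\le K\le\Lambda$ for some $\Lambda>0$.
\item\label{K2} $K$ is a nonincreasing and nonconstant function of $\abs x$.
\item\label{K3} $K$ is nondecreasing in $x_1$ and is not independent of $x_1$.
\item\label{K4} Either $n=3$ and $K$ is Lipschitz on $\R^3$, or $n=4$ and $\nabla K$ is Lipschitz on $\R^4$.
\end{enumerate}
For example, $K(x)=1+\mu((\abs x,\infty))$ satisfies \ref{K1} and \ref{K2} for every nonzero finite measure $\mu$ on $(0,\infty)$ without atoms. Such a function may converge arbitrarily slowly, may have infinitely many plateaus, and need not be differentiable. Our main theorem is the following.

\begin{thm}\label{thm:sym}
Let $n\ge3$ and let $K$ satisfy \ref{K1} and \ref{K2}. Then every solution $u\in C^2(\R^n)$ of \eqref{eq:main} is radially symmetric about the origin. Moreover, $\abs x^{(n-2)/2}u(x)$ lies between two positive constants for $\abs x\ge1$.
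\end{thm}

Monotonicity cannot be omitted: for $n\ge5$, Wei--Yan \cite{WY} constructed nonradial solutions for radial functions $K$ with a suitable local maximum at a positive radius. The case $\inf K=0$ is not treated here. Theorem \ref{thm:sym} gives a full classification.

\begin{coro}\label{coro}
Under the assumptions of Theorem \ref{thm:sym}, the map $u\mapsto u(0)$ is a bijection from the set of solutions of \eqref{eq:main} onto $(0,\infty)$. All the metrics $u^{4/(n-2)}dx^2$ are complete.
\end{coro}

For curvatures that are monotone in one direction, the answer depends on the dimension.

\begin{thm}\label{thm:liou}
{\rm(i)} If $n\in\{3,4\}$ and $K$ satisfies \ref{K1}, \ref{K3} and \ref{K4}, then \eqref{eq:main} has no solution.

{\rm(ii)} For every $n\ge5$ there is a smooth function $K$ satisfying \ref{K1}, with bounded derivatives of all orders and $\partial_1K>0$ everywhere, for which \eqref{eq:main} has a bounded solution.
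\end{thm}

Both theorems rest on a Harnack-type inequality. For a unit vector $e$ and $0<\theta<1$, let
\[
\mathcal C(e,\theta)=\{t\xi:\ t\ge0,\ \abs{\xi-e}\le\theta\}.
\]
We say that $K$ is nondecreasing along $\mathcal C(e,\theta)$ in a ball if $K(y)\ge K(x)$ for all points $x,y$ of the ball with $y-x\in\mathcal C(e,\theta)$.

\begin{thm}\label{thm:har}
Let $n\ge3$ and $0<\theta<1$. There are positive constants $\delta$ and $C$, depending only on $n$ and $\theta$, with the following property. Suppose that $K$ is continuous in $B_{3R}$, that $1\le K\le1+\delta$, and that $K$ is nondecreasing along some cone $\mathcal C(e,\theta)$ in $B_{3R}$. Then every positive solution of $\Delta u+Ku^{(n+2)/(n-2)}=0$ in $B_{3R}$ satisfies
\[
\Big(\max_{\overline B_R}u\Big)\Big(\min_{\overline B_{2R}}u\Big)\le CR^{2-n}
\qquad\text{and}\qquad
\int_{B_R}u^{\frac{2n}{n-2}}\,dx\le C.
\]
\end{thm}

Inequalities of this form go back to Schoen, who treated constant $K$. They were extended to variable $K$ by Schoen--Zhang \cite{SZ}, Li \cite{Li}, Chen--Lin \cite{CL1} and Zhang \cite{Z}, under smoothness and flatness conditions that become stronger as $n$ grows. Theorem \ref{thm:har} involves no derivative of $K$, and it is invariant under scaling. This is what allows us to apply it near infinity.

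The proof of Theorem \ref{thm:har} uses two known devices. The first, from Chen--Lin \cite{CL2}, is to follow a bubble up to the first radius at which the spherical minimum of the solution leaves it. The second is to displace the center of a conformal transformation in a direction in which $K$ increases, so that the resulting error has a sign. In \cite{CL1,Z,GGZ} this is combined with reflections to show that $\nabla K$ vanishes at blow-up points. Here we displace the center of the Pohozaev identity instead, and then let the displacement tend to zero.

The article is arranged as follows. In Section \ref{sec:sel} we state a sequential form of the Harnack-type inequality and select the blow-up points. The inequality is proved in Section \ref{sec:har}. In Section \ref{sec:asy} we use it to show that solutions are asymptotically radial. In Section \ref{sec:sym} we build a test function from the spherical mean of the solution, and prove Theorem \ref{thm:sym} by moving planes. Theorem \ref{thm:liou} is proved in Section \ref{sec:liou}. The Appendix contains the Pohozaev identity and some standard estimates.

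Throughout, we write
\[
p=\frac{n+2}{n-2},\qquad \alpha=\frac{n-2}{2},\qquad \sigma_n=\abs{\mathbb S^{n-1}}.
\]
The letters $C$ and $c$ denote positive constants that may change from line to line. We pass to subsequences without changing notation. If $\Delta u+Ku^p=0$ near $\partial B_r$ and $X(x)=ax+z_0$, with $a\in\R$ and $z_0\in\R^n$, we set
\begin{equation}\label{eq:P}
P(X,r;u)=\int_{\partial B_r}\Big[(X\cdot\nabla u+a\alpha u)\,\partial_\nu u-\frac{X\cdot\nu}{2}\abs{\nabla u}^2+\frac{X\cdot\nu}{p+1}Ku^{p+1}\Big]\,dS .
\end{equation}

\section{Rescaling and Selection}\label{sec:sel}

The next proposition contains Theorem \ref{thm:har} and the estimates needed for Theorem \ref{thm:liou}. Cases (H2) and (H3) are essentially known \cite{SZ,Li,CL1,Z}. We include them because they require only a few more lines.

\begin{prop}\label{prop:har}
Let $K_i$ be continuous functions on $B_3$ that converge locally uniformly and satisfy $\Lambda^{-1}\le K_i\le\Lambda$. Assume that one of the following holds for all $i$.
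\begin{enumerate}[label={\rm(H\arabic*)},leftmargin=5em]
\item $K_i$ is nondecreasing along a fixed cone $\mathcal C(e,\theta)$.
\item $n=3$ and $K_i$ has Lipschitz constant at most $\Lambda$.
\item $n=4$ and $\nabla K_i$ has Lipschitz constant at most $\Lambda$.
\end{enumerate}
If $u_i>0$ solves $\Delta u_i+K_iu_i^p=0$ in $B_3$, then the sequences $(\max_{\overline B_1}u_i)(\min_{\overline B_2}u_i)$ and $\int_{B_1}u_i^{p+1}$ are bounded.
\end{prop}

By Lemma \ref{lem:basic}(b),
\[
\int_{B_1}u_i^{p+1}\le\Big(\max_{\overline B_1}u_i\Big)\int_{B_1}u_i^p\le C\Big(\max_{\overline B_1}u_i\Big)\Big(\min_{\overline B_2}u_i\Big),
\]
so only the first sequence has to be considered. We argue by contradiction and suppose that it tends to infinity.

Let $x_i$ maximize $(\frac32-\abs x)^{n-2}u_i(x)$ over $\overline B_{3/2}$, and put
\[
d_i=\tfrac32-\abs{x_i},\qquad M_i=u_i(x_i),\qquad \Gamma_i=M_i^{1/\alpha},\qquad \ell_i=\tfrac12d_i\Gamma_i\le\Gamma_i .
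\]
For $\abs y\le\ell_i$ define
\[
v_i(y)=M_i^{-1}u_i(x_i+\Gamma_i^{-1}y),\qquad H_i(y)=K_i(x_i+\Gamma_i^{-1}y).
\]
Then $\Delta v_i+H_iv_i^p=0$ and $v_i(0)=1$. The choice of $x_i$ gives
\begin{equation}\label{eq:bdd}
v_i(y)\le\Big(1-\frac{\abs y}{2\ell_i}\Big)^{2-n}\le2^{n-2}
\end{equation}
and
\begin{equation}\label{eq:large}
\ell_i^{n-2}\min_{\overline B_{\ell_i}}v_i\ge2^{2-n}d_i^{n-2}M_i\min_{\overline B_2}u_i
\ge4^{2-n}\Big(\max_{\overline B_1}u_i\Big)\Big(\min_{\overline B_2}u_i\Big)\to\infty .
\end{equation}
Since $v_i(0)=1$, it follows that $\ell_i\to\infty$. Hence $\Gamma_i\to\infty$, and $H_i$ converges locally uniformly to a positive constant. After multiplying all $u_i$ by one constant and adjusting $\Lambda$, we may assume that this limit is $n(n-2)$. By \eqref{eq:bdd}, elliptic estimates and Lemma \ref{lem:CGS}(a),
\[
v_i\to U(y)=(1+\abs y^2)^{-\alpha}\qquad\text{in }C^1_{\rm loc}(\R^n).
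\]
We write $f_i=H_iv_i^p/((n-2)\sigma_n)$. The functions $f_i$ converge locally uniformly to $f=nU^p/\sigma_n$, and $\int_{\R^n}f=1$.

\section{Proof of the Harnack-Type Inequality}\label{sec:har}

We first show that $v_i$ is controlled by $U$ up to a certain radius $\rho_i$. We then show that, at the scale $\rho_i$, the limit of $v_i$ has a positive regular part. This will contradict the Pohozaev identity.

Green's function of the ball $B_s$, normalized to have the singularity $\abs{y-\eta}^{2-n}$, is at least $\abs{y-\eta}^{2-n}-(s-\abs\eta)^{2-n}$. Therefore, for $r<s\le\ell_i$ and $y\in B_s$,
\begin{equation}\label{eq:green}
v_i(y)\ge\min_{\partial B_s}v_i+\int_{B_r}\big(\abs{y-\eta}^{2-n}-(s-\abs\eta)^{2-n}\big)f_i(\eta)\,d\eta .
\end{equation}

\subsection{Comparison with the Bubble}
Let $\epsilon\in(0,\frac12)$ be a constant to be fixed below, and set $g_i(r)=r^{n-2}\min_{\partial B_r}v_i$. On bounded intervals $g_i$ converges uniformly to $r^{n-2}(1+r^2)^{-\alpha}<1$, while $g_i(\ell_i)\to\infty$ by \eqref{eq:large}. Let $\rho_i$ be the smallest radius with $g_i(\rho_i)=1+\epsilon$. Then
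\begin{equation}\label{eq:rho}
\rho_i\to\infty\qquad\text{and}\qquad\rho_i/\ell_i\to0 .
\end{equation}
The second limit follows from \eqref{eq:large} and the inequality $\rho_i^{n-2}\min_{\overline B_{\ell_i}}v_i\le1+\epsilon$.

\begin{lem}\label{lem:bubble}
If $\epsilon$ is small enough, then $v_i\le CU$ in $B_{\epsilon\rho_i/2}$ for all large $i$.
\end{lem}

\begin{proof}
Apply \eqref{eq:green} with $s=\ell_i$ and $r=\epsilon\rho_i$, at a point $y\in\partial B_{\rho_i}$ where $v_i(y)=(1+\epsilon)\rho_i^{2-n}$. By \eqref{eq:rho}, the kernel is at least $((1+\epsilon)^{2-n}-o(1))\rho_i^{2-n}$. Hence
\[
\int_{B_{\epsilon\rho_i}}f_i\le(1+\epsilon)^{n-1}+o(1).
\]
Choose $R_1$ with $\int_{B_{R_1}}f\ge1-\epsilon$. Using \eqref{eq:bdd}, we obtain for large $i$
\[
\int_{B_{\epsilon\rho_i}\setminus B_{R_1}}v_i^{p+1}\le C\int_{B_{\epsilon\rho_i}\setminus B_{R_1}}f_i\le C_1\epsilon ,
\]
where $C_1$ depends only on $n$ and $\Lambda$. Fix $\epsilon$ so that $C_1\epsilon\le\epsilon_0$, with $\epsilon_0$ as in Lemma \ref{lem:basic}(a).

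If $2R_1\le r\le\epsilon\rho_i/2$, that lemma applies in $B_{r/2}(y)$ for every $y\in\partial B_r$. A chain of such balls along $\partial B_r$ gives
\[
\max_{\partial B_r}v_i\le C\min_{\partial B_r}v_i\le C(1+\epsilon)r^{2-n},
\]
where the last step uses $r\le\rho_i$. In $B_{2R_1}$ the estimate follows from \eqref{eq:bdd}.
\end{proof}

\subsection{Positivity of the Regular Part}
The functions $w_i(z)=\rho_i^{n-2}v_i(\rho_iz)$ solve
\[
\Delta w_i+\widehat K_iw_i^p=0,\qquad\widehat K_i(z)=\rho_i^{-2}H_i(\rho_iz).
\]

\begin{lem}\label{lem:reg}
Along a subsequence, $w_i\to\abs z^{2-n}+h$ in $C^1_{\rm loc}(B_{\epsilon/2}\setminus\{0\})$, where $h$ is harmonic in $B_{\epsilon/2}$ and $h\ge\epsilon$. For $0<r<\epsilon/2$ and $X=az+z_0$,
\begin{equation}\label{eq:Plim}
\lim_{i\to\infty}P(X,r;w_i)=-(n-2)\sigma_n\big(a\alpha h(0)+z_0\cdot\nabla h(0)\big).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:bubble}, $w_i\le C\abs z^{2-n}$ in $B_{\epsilon/2}$. So $w_i$ converges in $L^1(B_{\epsilon/2})$, and in $C^1$ on compact sets that avoid the origin. By the same lemma and dominated convergence,
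\[
-\Delta w_i=(n-2)\sigma_n\rho_i^nf_i(\rho_iz)\ \longrightarrow\ (n-2)\sigma_n\delta_0
\]
as measures on $B_{\epsilon/2}$. Thus the limit is $\abs z^{2-n}+h$ with $h$ harmonic.

Now use \eqref{eq:green} with $s=\rho_i$, $y=\rho_iz$ and a fixed radius $r=R$. Multiplying by $\rho_i^{n-2}$ and letting $i\to\infty$, we find
\[
\abs z^{2-n}+h(z)\ge1+\epsilon+(\abs z^{2-n}-1)\int_{B_R}f .
\]
Letting $R\to\infty$ gives $h\ge\epsilon$.

Since $\widehat K_i\to0$, the limit in \eqref{eq:Plim} is the integral of the first two terms of \eqref{eq:P}, evaluated at $G+h$ with $G=\abs z^{2-n}$. This expression is quadratic. The part containing only $h$ vanishes by \eqref{eq:poh} with $K=0$. The integrand containing only $G$ is $\frac12(z_0\cdot\nu)(\partial_\nu G)^2$, which is odd. The mixed integrand is
\[
(X\cdot\nabla h+a\alpha h)\,\partial_\nu G+a\alpha G\,\partial_\nu h .
\]
The function $X\cdot\nabla h+a\alpha h$ is harmonic, and $\partial_\nu h$ has integral zero. So \eqref{eq:Plim} follows from the mean value property.
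\end{proof}

\subsection{Completion of the Proof of Theorem \ref{thm:har}}

\begin{proof}[Proof of Proposition \ref{prop:har}]
It suffices to show that $h(0)\le0$, since this contradicts Lemma \ref{lem:reg}.

\emph{Case} (H1). For $0<r<\epsilon/2$ take $X=z+(r/\theta)e$. Then
\[
X(z)=\frac r\theta\Big(e+\frac{\theta z}r\Big)\in\mathcal C(e,\theta)\qquad\text{for }\abs z\le r.
\]
Since $\widehat K_i$ is nondecreasing along this cone, Lemma \ref{lem:poh}(b) gives $P(X,r;w_i)\ge0$. By \eqref{eq:Plim},
\[
\alpha h(0)+\frac r\theta\,e\cdot\nabla h(0)\le0 .
\]
The function $h$ does not depend on $r$. Letting $r\to0$, we get $h(0)\le0$.

\emph{Cases} (H2) \emph{and} (H3). Take $r=\epsilon/4$. By Lemma \ref{lem:poh}(a) and a change of variables,
\begin{align}
(p+1)P(z,r;w_i)&=\rho_i^{n-2}\int_{B_{r\rho_i}}v_i^{p+1}\,y\cdot\nabla H_i\,dy,\label{eq:dil}\\
(p+1)P(e_k,r;w_i)&=\rho_i^{n-1}\int_{B_{r\rho_i}}v_i^{p+1}\,\partial_kH_i\,dy.\label{eq:tra}
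\end{align}
Recall that $v_i\le CU$ in $B_{r\rho_i}$, that $\int(1+\abs y^2)U^{p+1}<\infty$, and that $\rho_i/\Gamma_i\to0$.

Under (H2) we have $\abs{\nabla H_i}\le C\Gamma_i^{-1}$, so \eqref{eq:dil} is $O(\rho_i/\Gamma_i)$.

Under (H3) we have $\nabla H_i(y)=\nabla H_i(0)+O(\Gamma_i^{-2}\abs y)$. The left side of \eqref{eq:tra} is bounded by \eqref{eq:Plim}, so $\abs{\nabla H_i(0)}\le C(\rho_i^{-3}+\Gamma_i^{-2})$. Then \eqref{eq:dil} is $O(\rho_i^{-1}+\rho_i^2\Gamma_i^{-2})$.

In both cases \eqref{eq:dil} tends to zero, and \eqref{eq:Plim} gives $h(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:har}]
By scaling and rotation we may take $R=1$ and fix $e$. If the theorem were false, there would be functions $K_i\to1$ satisfying (H1), and corresponding solutions, for which one of the two quantities is unbounded. This contradicts Proposition \ref{prop:har}.
\end{proof}

\section{Solutions Are Asymptotically Radial}\label{sec:asy}

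In this section and the next, $K$ satisfies \ref{K1} and \ref{K2}, and $u$ solves \eqref{eq:main}. We write $K_\infty=\inf K>0$. By Lemma \ref{lem:poh}(c), the function $r\mapsto P(x,r;u)$ is nonincreasing, and there are $\tau>0$ and $r_0>0$ such that
\begin{equation}\label{eq:tau}
P(x,r;u)\le-\tau\qquad\text{for }r\ge r_0 .
\end{equation}

\begin{prop}\label{prop:asy}
Let $R_j\to\infty$ and $u_j(x)=R_j^\alpha u(R_jx)$. A subsequence of $u_j$ converges in $C^1_{\rm loc}(\R^n\setminus\{0\})$ to a positive radial solution $u_\infty$ of $\Delta u_\infty+K_\infty u_\infty^p=0$ with $P(x,1;u_\infty)\le-\tau$.
\end{prop}

\begin{proof}
The function $u_j$ solves the equation with coefficient $K_j(x)=K(R_jx)$. We have $K_j\ge K_\infty$, and $K_j\to K_\infty$ locally uniformly in $\R^n\setminus\{0\}$. For every fixed $r>0$ and all large $j$,
\begin{equation}\label{eq:tauj}
P(x,r;u_j)=P(x,rR_j;u)\le-\tau .
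\end{equation}

Fix $x_0\ne0$, and let $e=-x_0/\abs{x_0}$ and $s=\abs{x_0}/12$. If $x\in B_{3s}(x_0)$ and $\abs{\xi-e}\le\frac12$, then
\[
\xi\cdot x\le-\tfrac12\abs{x_0}+\tfrac32\cdot\tfrac14\abs{x_0}<0 .
\]
Hence $K_j$ is nondecreasing along $\mathcal C(e,\frac12)$ in $B_{3s}(x_0)$. For large $j$, Theorem \ref{thm:har} applies in this ball to $K_\infty^{1/(p-1)}u_j$. In particular, $u_j^{p+1}$ is bounded in $L^1_{\rm loc}(\R^n\setminus\{0\})$.

Suppose that $\max_{\overline B_s(x_0)}u_j\to\infty$ along a subsequence. Then Theorem \ref{thm:har} gives $\min_{\overline B_{2s}(x_0)}u_j\to0$. By Lemma \ref{lem:cpt}, a further subsequence tends to zero in $C^1_{\rm loc}$ away from the origin and a discrete set $S$. Choose $r$ such that $\partial B_r$ does not meet $S$. Then $P(x,r;u_j)\to0$, which contradicts \eqref{eq:tauj}.

Thus $u_j$ is locally bounded in $\R^n\setminus\{0\}$. A subsequence converges in $C^1_{\rm loc}$ to a solution $u_\infty\ge0$, and $P(x,1;u_\infty)\le-\tau$. So $u_\infty\not\equiv0$, and $u_\infty>0$ by the strong maximum principle. If $u_\infty$ extended to a solution on $\R^n$, Lemma \ref{lem:poh}(a) would give $P(x,1;u_\infty)=0$. Therefore $u_\infty$ is radial by Lemma \ref{lem:CGS}(b).
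\end{proof}

We record the consequences in cylindrical variables. Let a bar denote the mean over $\partial B_r$, and for $t=\log r$ put
\[
\varphi(t)=r^\alpha\,\overline u(r),\qquad q=\frac{\varphi'}{\varphi},\qquad
W(t)=r^2K(r)\frac{\overline{u^p}(r)}{\overline u(r)},\qquad\gamma=\frac n{n-2}.
\]
Averaging \eqref{eq:main} over spheres gives $\varphi''=(\alpha^2-W)\varphi$, that is,
\begin{equation}\label{eq:ric}
q'=\alpha^2-W-q^2 .
\end{equation}

\begin{lem}\label{lem:cyl}
As $\abs x=e^t\to\infty$, the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\abs x^\alpha u(x)$ and $\varphi(t)$ stay between two positive constants, and $q(t)$ is bounded.
\item $\abs x^2K(x)u(x)^{p-1}-W(t)\to0$.
\item $\limsup\,(W+\gamma q^2)<\gamma\alpha^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Each statement can be checked along an arbitrary sequence $\abs x=R_j\to\infty$, after passing to a subsequence. Parts (a) and (b) hold because the limit in Proposition \ref{prop:asy} is positive and radial. For a radial solution, substitution in \eqref{eq:P} gives
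\[
P(x,1;u_\infty)=\frac{\sigma_n}{2}\,\varphi^2\Big(q^2-\alpha^2+\frac W\gamma\Big),
\]
where $\varphi,q,W$ are now formed from $u_\infty$ and evaluated at $t=0$. The left side is at most $-\tau$, and $\varphi$ has an upper bound independent of the sequence by (a). This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm:sym}}\label{sec:sym}

The potential $pKu^{p-1}$ is of order $\abs x^{-2}$ at infinity, with a coefficient that is not small and need not converge. The usual power functions therefore do not give a maximum principle for the reflected differences. We use instead a test function built from $\varphi$.

\subsection{Construction of the Test Function}

\begin{lem}\label{lem:test}
There are $R_0>0$ and a positive $C^2$ function $\Phi$ on $\{x_1\ge0\}\setminus\{0\}$ such that $u/\Phi\to0$ as $\abs x\to\infty$ and
\[
\Delta\Phi+pKu^{p-1}\Phi<0\qquad\text{for }x_1\ge0,\ \abs x\ge R_0 .
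\]
\end{lem}

\begin{proof}
Let $\Theta>0$ be the first Dirichlet eigenfunction of a spherical cap that is slightly larger than the hemisphere $\{x_1\ge0\}$ and concentric with it. Its eigenvalue $\mu$ can be made as close to $n-1$ as we wish. For $\beta>0$ define
\[
\Phi(x)=\abs x^{\beta-\alpha}\,\varphi(\log\abs x)^\gamma\,\Theta(x/\abs x).
\]
Since $\Theta$ has a positive minimum on the closed hemisphere, Lemma \ref{lem:cyl}(a) gives $u/\Phi\le C\abs x^{-\beta}$ for large $\abs x$. By \eqref{eq:ric},
\[
\abs x^2\frac{\Delta\Phi}{\Phi}=\gamma q'+(\gamma q+\beta)^2-\alpha^2-\mu
=(\gamma-1)\alpha^2-\gamma W+\gamma(\gamma-1)q^2+2\beta\gamma q+\beta^2-\mu .
\]
Note that $\gamma-1=p-\gamma=1/\alpha$. Using Lemma \ref{lem:cyl}(b), we obtain
\[
\abs x^2\,\frac{\Delta\Phi+pKu^{p-1}\Phi}{\Phi}=\alpha+\frac{W+\gamma q^2}{\alpha}-\mu+2\beta\gamma q+\beta^2+o(1)
\qquad\text{as }\abs x\to\infty .
\]
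By Lemma \ref{lem:cyl}(c), the upper limit of the sum of the first two terms is strictly less than $\alpha+\gamma\alpha=n-1$. Since $q$ is bounded, it remains to choose $\mu$ close to $n-1$, then $\beta$ small, and then $R_0$ large.
\end{proof}

For $\lambda>0$ set
\[
\Sigma_\lambda=\{x_1>\lambda\},\qquad x^\lambda=(2\lambda-x_1,x_2,\dots,x_n),\qquad w^\lambda(x)=u(x^\lambda)-u(x).
\]
In $\Sigma_\lambda$ we have $\abs{x^\lambda}<\abs x$, so $K(x^\lambda)\ge K(x)$ and
\begin{equation}\label{eq:w}
\Delta w^\lambda(x)\le K(x)\big(u(x)^p-u(x^\lambda)^p\big).
\end{equation}

\begin{lem}\label{lem:mp}
If $w^\lambda\ge0$ in $\Sigma_\lambda\cap B_{R_0}$, then $w^\lambda\ge0$ in $\Sigma_\lambda$.
\end{lem}

\begin{proof}
Suppose not. The quotient $w^\lambda/\Phi$ vanishes on $\partial\Sigma_\lambda$ and is at least $-u/\Phi$, which tends to zero at infinity. So it attains a negative minimum $-k$ at some $\bar x\in\Sigma_\lambda$, and $\abs{\bar x}\ge R_0$. The function $w^\lambda+k\Phi$ has a zero minimum at $\bar x$. Hence, at this point,
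\[
\Delta w^\lambda+pKu^{p-1}w^\lambda\ge-k\big(\Delta\Phi+pKu^{p-1}\Phi\big)>0 .
\]
On the other hand, $w^\lambda(\bar x)<0$, so \eqref{eq:w} and the mean value theorem show that the left side is nonpositive.
\end{proof}

\subsection{Completion of the Proof of Theorem \ref{thm:sym}}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
By Lemma \ref{lem:mp}, $w^\lambda\ge0$ in $\Sigma_\lambda$ for all $\lambda\ge R_0$. Thus
\[
\bar\lambda=\inf\{\lambda>0:\ w^{\lambda'}\ge0\text{ in }\Sigma_{\lambda'}\text{ for all }\lambda'\ge\lambda\}
\]
is well defined. Suppose that $\bar\lambda>0$. Then $w^{\bar\lambda}\ge0$ in $\Sigma_{\bar\lambda}$, and $w^{\bar\lambda}$ is superharmonic there by \eqref{eq:w}.

If $w^{\bar\lambda}\equiv0$, the equation gives $K(x^{\bar\lambda})=K(x)$ for all $x$. The function $s\mapsto K(se_1)$ is then symmetric about both $0$ and $\bar\lambda$, hence periodic. This is impossible by \ref{K2}. The strong maximum principle and Hopf's lemma now give
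\begin{equation}\label{eq:hopf}
w^{\bar\lambda}>0\ \text{ in }\Sigma_{\bar\lambda},\qquad\partial_1w^{\bar\lambda}>0\ \text{ on }\partial\Sigma_{\bar\lambda}.
\end{equation}
By the definition of $\bar\lambda$ and Lemma \ref{lem:mp}, there are $\lambda_j\uparrow\bar\lambda$ and $y_j\in\Sigma_{\lambda_j}\cap B_{R_0}$ with $w^{\lambda_j}(y_j)<0$. By the first part of \eqref{eq:hopf}, a subsequence of $y_j$ converges to a point $\bar y\in\partial\Sigma_{\bar\lambda}$. Since $w^{\lambda_j}=0$ on $\partial\Sigma_{\lambda_j}$, the mean value theorem yields $\partial_1w^{\bar\lambda}(\bar y)\le0$. This contradicts the second part of \eqref{eq:hopf}.

Therefore $\bar\lambda=0$, and $u(-x_1,x_2,\dots,x_n)\ge u(x)$ for $x_1>0$. The direction $e_1$ is arbitrary, so $u$ is radial. The two-sided bound is Lemma \ref{lem:cyl}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
For each $a>0$, the radial initial value problem with $u(0)=a$ and $u'(0)=0$ has a unique solution, which decreases as long as it is positive. If it had a first zero at $R$, then $u'(R)<0$ and
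\[
P(x,R;u)=\tfrac12\sigma_nR^nu'(R)^2>0 .
\]
This contradicts Lemma \ref{lem:poh}(c). So the radial solution is positive on $\R^n$. By Theorem \ref{thm:sym} there are no other solutions. The metrics are complete because $u^{2/(n-2)}\ge c/(1+\abs x)$.
\end{proof}

\section{Proof of Theorem \ref{thm:liou}}\label{sec:liou}

Assume first that $n\in\{3,4\}$, that $K$ satisfies \ref{K1}, \ref{K3} and \ref{K4}, and that $u$ solves \eqref{eq:main}. We show that the flux produced by $\partial_1K$ can reach infinity only along a chain of unit balls on which $u$ is bounded below. We then show that there is no room for such a chain in these dimensions.

\subsection{Two Estimates}

\begin{lem}\label{lem:light}
For every $\epsilon>0$ there is $\eta>0$ with the following property. If $\min_{\overline B_1(y)}u\le\eta$, then the set of $s\in(0,1)$ such that $u\le\epsilon$ on $\partial B_s(y)$ has measure at least $\frac12$.
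\end{lem}

\begin{proof}
Every sequence of translates of $K$ has a locally uniformly convergent subsequence, and it satisfies (H2) or (H3) after enlarging $\Lambda$. By Proposition \ref{prop:har}, $\int_{B_1(y)}u^{p+1}$ is therefore bounded independently of $y$.

If the lemma fails, there are points $y_i$ with $\min_{\overline B_1(y_i)}u\to0$ for which the set has measure less than $\frac12$. By Lemma \ref{lem:cpt}, a subsequence of $u(y_i+\cdot)$ tends to zero locally uniformly in $\overline B_1$ away from finitely many points. So the measure of the set tends to $1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:trunc}
There is a constant $C$ such that, for all $\epsilon>0$ and $R>0$,
\[
\int_{B_{2R}\cap\{u\le\epsilon\}}\big(\abs{\nabla u}^2+u^{p+1}\big)\le C\epsilon R^\alpha .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(b) and H\"older's inequality,
\[
\int_{B_{3R}}u^p\le CR^\alpha,\qquad\int_{B_{3R}}u\le CR^{\alpha+2}.
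\]
The first bound takes care of the term $u^{p+1}$. Let $0\le\zeta\le1$ be supported in $B_{3R}$, with $\zeta=1$ on $B_{2R}$ and $\abs{\Delta\zeta}\le CR^{-2}$. Put $\Psi(s)=\int_0^s\min(t,\epsilon)\,dt\le\epsilon s$. Multiplying \eqref{eq:main} by $\zeta\min(u,\epsilon)$ and integrating, we get
\[
\int_{\{u\le\epsilon\}}\zeta\abs{\nabla u}^2=\int\zeta Ku^p\min(u,\epsilon)+\int\Psi(u)\Delta\zeta\le C\epsilon R^\alpha .\qedhere
\]
\end{proof}

\subsection{Nonexistence for $n=3,4$}

\begin{proof}[Proof of Theorem \ref{thm:liou}{\rm(i)}]
The locally Lipschitz vector field
\[
T=\partial_1u\,\nabla u-\frac12\abs{\nabla u}^2e_1+\frac{Ku^{p+1}}{p+1}\,e_1
\]
satisfies $\dv T=u^{p+1}\partial_1K/(p+1)\ge0$. By \ref{K3}, $F=\int_{B_{r_0}}\dv T>0$ for some $r_0\ge2$. Consequently
\begin{equation}\label{eq:flux}
F\le\int\chi\,\dv T\le C\int\big(\abs{\nabla u}^2+u^{p+1}\big)\abs{\nabla\chi}
\end{equation}
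for every compactly supported Lipschitz function $\chi\ge0$ that equals $1$ on $B_{r_0}$.

\emph{Step 1: a path on which $u$ is mostly not small.} Let $\epsilon>0$ and $R\ge r_0$. Define the cost of a polygonal path to be the length of its part in $\{u\le\epsilon\}$. Let $d(x)$ be the infimum of the costs of paths from $\overline B_R$ to $x$. Then $d$ is $1$-Lipschitz, vanishes on $\overline B_R$, and is locally constant on the open set $\{u>\epsilon\}$.

Suppose that $d\ge R/8$ on $\partial B_{2R}$. Let $\chi=(1-8d/R)_+$ in $B_{2R}$ and $\chi=0$ outside. Then \eqref{eq:flux} and Lemma \ref{lem:trunc} give
\[
F\le C_2\,\epsilon R^{\alpha-1}\le C_2\,\epsilon ,
\]
because $\alpha\le1$. The constant $C_2$ does not depend on $\epsilon$ or $R$. Fix $\epsilon<F/C_2$, and take $\eta$ from Lemma \ref{lem:light}. It follows that for every $R\ge r_0$ there is a path in $\overline B_{2R}$, from $\overline B_R$ to a point $x^*\in\partial B_{2R}$, whose cost is less than $R/8$.

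\emph{Step 2: a chain of balls.} Let $y_0$ be the initial point of this path. As long as $\abs{y_k-x^*}>1$, let $y_{k+1}$ be the last point of the path in $\overline B_1(y_k)$. Then
\[
1\le\abs{y_j-y_k}\le\abs{j-k}\qquad\text{for }j\ne k .
\]
The process therefore stops at some $y_L$, and $L\ge R-1\ge R/2$.

For $k<L$, the arc from $y_k$ to $y_{k+1}$ meets every sphere $\partial B_s(y_k)$ with $0<s<1$. If $\min_{\overline B_1(y_k)}u\le\eta$, this arc costs at least $\frac12$ by Lemma \ref{lem:light}. This can happen for at most $R/4\le L/2$ indices. Hence the set
\[
I=\{0\le k<L:\ u>\eta\text{ on }\overline B_1(y_k)\}
\]
has at least $L/2$ elements. The balls $B_{1/2}(y_k)$ are disjoint and are contained in $B_{6L}$. By Lemma \ref{lem:basic}(b),
\begin{equation}\label{eq:up}
\int_{B_{6L}}u^p\le CL^\alpha .
\end{equation}
In the rest of the proof, constants may depend on $\eta$ but not on $R$.

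\emph{Step 3: the contradiction.} If $n=3$, the left side of \eqref{eq:up} is at least $cL$, while $\alpha=\frac12$. This is impossible for large $R$.

Let $n=4$, so that $p=3$ and $\alpha=1$. Green's formula on large balls shows that $u$ dominates the Newtonian potential of $Ku^3$. Hence
\[
u(x)\ge c\sum_{k\in I}\big(1+\abs{x-y_k}\big)^{-2}.
\]
Let $s\le L$ be a power of $2$. Divide $\{0,\dots,L-1\}$ into at most $2L/s$ blocks, each consisting of at most $s$ consecutive integers. By H\"older's inequality, the number of triples $(i,j,k)\in I^3$ that lie in a single block is at least
\[
(L/2)^3(2L/s)^{-2}=Ls^2/32 .
\]
For such a triple, the product
\[
(1+\abs{x-y_i})^{-2}(1+\abs{x-y_j})^{-2}(1+\abs{x-y_k})^{-2}
\]
is at least $(4s)^{-6}$ on the annulus $\{s\le\abs{x-y_i}<2s\}\subset B_{6L}$. Its integral over this annulus is thus at least $cs^{-2}$. For a fixed triple, the annuli belonging to different $s$ are disjoint. Expanding the cube of the sum and adding over $s$, we find
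\[
\int_{B_{6L}}u^3\ge c\sum_s Ls^2\cdot s^{-2}\ge cL\log L .
\]
This contradicts \eqref{eq:up} for large $R$.
\end{proof}

\subsection{A Solution for $n\ge5$}

\begin{proof}[Proof of Theorem \ref{thm:liou}{\rm(ii)}]
Write $x=(x_1,x')$, and let $\omega=(1+\abs{x'}^2)^{1/2}$ and $s=\omega^{-2}\in(0,1]$. Then $\abs{\nabla\omega}^2=1-s$ and $\Delta\omega=(n-2+s)/\omega$. The function $u_0=\omega^{-\alpha}$ satisfies $u_0^{p-1}=s$ and
\[
-\Delta u_0=K_0u_0^p,\qquad K_0=\alpha\big(\alpha-1+(\alpha+2)s\big).
\]
Since $n\ge5$, we have $\alpha>1$, so $K_0$ lies between two positive constants. Also $(p-1)K_0\ge2(\alpha-1)\ge1$.

We now perturb $u_0$. Put
\[
\kappa=\frac1{2(n-1)},\qquad\psi=e^{-\kappa\omega},\qquad\chi(x_1)=\tanh(\kappa x_1/4).
\]
A direct computation gives
\[
\Delta\psi+2\nabla\log u_0\cdot\nabla\psi=b\psi,\qquad b=\kappa^2(1-s)-\frac{s}{2\omega}.
\]
Therefore
\begin{equation}\label{eq:pos}
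(p-1)sK_0+b\ge\kappa^2(1-s)+\frac s2\ge\kappa^2,\qquad\chi'>0,\qquad\chi'''\ge-\frac{\kappa^2}8\chi' .
\end{equation}
For small $\epsilon>0$ define $u=u_0(1-\epsilon\chi\psi)$ and $K=-\Delta u/u^p$. Then $u$ is a bounded solution of \eqref{eq:main}, and
\[
K=K_0(1-\epsilon\chi\psi)^{1-p}+\epsilon\omega^2\psi\,(b\chi+\chi'')(1-\epsilon\chi\psi)^{-p}.
\]
All derivatives of $K$ are bounded, and $K\to K_0$ uniformly as $\epsilon\to0$. So \ref{K1} holds for small $\epsilon$. Finally,
\[
\partial_1K=\frac{\epsilon\omega^2\psi}{(1-\epsilon\chi\psi)^p}
\Big[\big((p-1)sK_0+b\big)\chi'+\chi'''+\frac{p\epsilon\psi(b\chi+\chi'')}{1-\epsilon\chi\psi}\,\chi'\Big].
\]
By \eqref{eq:pos}, the bracket is at least $(\frac78\kappa^2-C\epsilon)\chi'$, which is positive for small $\epsilon$.
\end{proof}

\section{Appendix}

\subsection{The Pohozaev Identity}
Let $K$ be continuous near $\overline B_r$, let $u\in C^2(\overline B_r)$ be a nonnegative solution of $\Delta u+Ku^p=0$, and let $X=ax+z_0$. Since $\alpha=n/(p+1)$,
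\[
\dv\Big[(X\cdot\nabla u+a\alpha u)\nabla u-\frac12\abs{\nabla u}^2X\Big]
=(X\cdot\nabla u+a\alpha u)\Delta u=-\frac K{p+1}\dv(u^{p+1}X).
\]
Integration over $B_r$ gives
\begin{equation}\label{eq:poh}
(p+1)P(X,r;u)=\int_{\partial B_r}Ku^{p+1}\,X\cdot\nu\,dS-\int_{B_r}K\dv(u^{p+1}X)\,dx .
\end{equation}

\begin{lem}\label{lem:poh}
{\rm(a)} If $K$ is Lipschitz, then $(p+1)P(X,r;u)=\int_{B_r}u^{p+1}X\cdot\nabla K$.

{\rm(b)} If $K$ is nondecreasing along $\mathcal C(e,\theta)$ in a larger ball and $X(\overline B_r)\subset\mathcal C(e,\theta)$, then $P(X,r;u)\ge0$.

{\rm(c)} If $K$ is radial and monotone, then, as a Stieltjes integral,
\[
(p+1)P(x,r;u)=\int_0^rm(s)\,dK(s),\qquad m(s)=s\int_{\partial B_s}u^{p+1}\,dS .
\]
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:poh} by the divergence theorem. For (b), replace $K$ on the right side of \eqref{eq:poh} by a mollification $\widetilde K$, keeping $u$ fixed. The result is $\int_{B_r}u^{p+1}X\cdot\nabla\widetilde K$, which is nonnegative. Now let $\widetilde K\to K$ uniformly. For (c), note that $m(s)=\int_{B_s}\dv(u^{p+1}x)$. So the right side of \eqref{eq:poh} is $K(r)m(r)-\int_0^rK\,dm$, and we integrate by parts.
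\end{proof}

\subsection{Standard Estimates}
We use the following results of \cite[Section 8]{CGS}.

\begin{lem}\label{lem:CGS}
{\rm(a)} Every positive $C^2$ solution of $\Delta U+n(n-2)U^p=0$ in $\R^n$ has the form $U(y)=\lambda^\alpha(1+\lambda^2\abs{y-y_0}^2)^{-\alpha}$ with $\lambda>0$ and $y_0\in\R^n$.

{\rm(b)} A positive $C^2$ solution of the same equation in $\R^n\setminus\{0\}$ either extends to a solution on $\R^n$ or is radially symmetric about the origin.
\end{lem}

\begin{lem}\label{lem:basic}
Let $u>0$ solve $\Delta u+Ku^p=0$, with $\Lambda^{-1}\le K\le\Lambda$. There are positive constants $\epsilon_0$ and $C$, depending only on $n$ and $\Lambda$, such that the following hold.

{\rm(a)} If the equation holds in $B_{2r}$ and $\int_{B_{2r}}u^{p+1}\le\epsilon_0$, then
\[
\max_{\overline B_r}u\le Cr^{-\alpha}\qquad\text{and}\qquad\max_{\overline B_r}u\le C\min_{\overline B_r}u.
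\]

{\rm(b)} If the equation holds in $B_{3R}$, then
\[
\int_{B_R}u^p\le CR^{n-2}\min_{\overline B_{2R}}u\le CR^\alpha.
\]
\end{lem}

\begin{proof}
Part (a) is the usual small energy estimate. The potential $Ku^{p-1}$ is small in $L^{n/2}(B_{2r})$, so the Brezis--Kato argument \cite{BK} and local elliptic estimates give $u\le Cr^{-\alpha}$ in $B_{3r/2}$. The potential is then at most $Cr^{-2}$ there, and the linear Harnack inequality applies.

For (b), Green's function of $B_{5R/2}$ is at least $cR^{2-n}$ on $\overline B_{2R}\times B_R$. This gives the first inequality. With $m=\min_{\overline B_{2R}}u$, that inequality implies $m^pR^n\le CR^{n-2}m$. Hence $m\le CR^{-\alpha}$.
\end{proof}

\begin{lem}\label{lem:cpt}
Let $D\subset\R^n$ be open and connected, and let $u_i>0$ solve $\Delta u_i+K_iu_i^p=0$ in $D$, with $\Lambda^{-1}\le K_i\le\Lambda$. Suppose that $u_i^{p+1}$ is bounded in $L^1_{\rm loc}(D)$, and that $\min_Eu_i\to0$ for some compact set $E\subset D$. Then there is a set $S$ without accumulation points in $D$ such that a subsequence of $u_i$ tends to zero in $C^1_{\rm loc}(D\setminus S)$.
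\end{lem}

\begin{proof}
The functions $u_i$ are positive and superharmonic. The mean value inequality, applied along chains of balls, shows that $u_i\to0$ in $L^1_{\rm loc}(D)$. Along a subsequence, $u_i^{p+1}dx$ converges weakly to a Radon measure on $D$. Let $S$ be the set of its atoms of mass at least $\epsilon_0$. By Lemma \ref{lem:basic}(a), $u_i$ is locally bounded in $D\setminus S$. The conclusion follows from interior $W^{2,q}$ estimates with $q>n$.
\end{proof}

\end{document}
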